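# Λ-schemes of finite type come from tori and complex multiplication

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the structure of schemes of finite type over a number ring that carry commuting Frobenius lifts at almost all primes. They are covered by torus torsors over abelian varieties with complex multiplication. No properness, smoothness or polarization is assumed. We deduce that the Borger–de Smit form of Hilbert's twelfth problem has a negative answer for every number field other than $\mathbb Q$ and the imaginary quadratic fields. Over $\mathbb Q$ we obtain, away from finitely many primes, the toric uniformization predicted by Borger.

## 1. Introduction

Let $K\subset\bar K\subset\mathbb C$ be a number field. In this paper a **Λ-scheme** is a reduced, flat, separated scheme $\mathcal X$ of finite type over $O_K[1/N]$ with commuting endomorphisms $\psi_{\mathfrak p}$, one for each prime $\mathfrak p\nmid N$, such that $\psi_{\mathfrak p}$ reduces modulo $\mathfrak p$ to the $\mathrm{Nm}(\mathfrak p)$-power Frobenius. We freely replace $N$ by a multiple.

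Write $X=\mathcal X_K$, and define $\psi_{\mathfrak a}$ multiplicatively for ideals $\mathfrak a$ prime to $N$. The monoid
$$M=M_N=\{a\in O_K:\ a\text{ totally positive},\ a\equiv1 \bmod N\}$$
acts through $\psi_a=\psi_{(a)}$. Let $X_{\rm fin}\subset X(\bar K)$ be the set of points with finite orbit under the $\psi_{\mathfrak a}$.

### Previous results

Borger and de Smit [BS1, BS2] treated the case $\dim X=0$ by class field theory. It follows from their argument that $K(X_{\rm fin})/K$ is abelian. In [BS3, (Q1)] they ask whether, for a given $K$, the periodic loci of one Λ-scheme of finite type generate all ray class fields. These loci lie in $X_{\rm fin}$. They prove that the answer is yes for $\mathbb Q$ and for imaginary quadratic fields, and leave the other fields open.

For $K=\mathbb Q$, Clauwens [Cl] used Ritt's theorem to classify the Λ-structures on the affine line. Borger [B] proved that smooth proper Λ-schemes have abelian Artin–Tate cohomology. He predicted that all Λ-schemes of finite type come from toric varieties.

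The strongest related result I know is due to Ji, Song and Xie [JSX], extending Dinh and Sibony [DS]. They show that commuting *polarized* endomorphisms of a normal *projective* variety, with multiplicatively independent degrees, come from torus torsors over abelian varieties. They also characterize abelian backward orbits of polarized maps by complex multiplication. Their theorems do not apply to a general Λ-scheme. There the $\psi_{\mathfrak p}$ are not known to be finite, and the Frobenius congruence does not bound their degrees (consider $x^p+px^{1000p}$).

### New results

**Theorem A.** *Suppose $K$ is neither $\mathbb Q$ nor imaginary quadratic. For every Λ-scheme, $K^{\rm ab}$ has infinite degree over $K(X_{\rm fin})$. More precisely, let $m$ be a product of $k$ distinct, sufficiently large primes that split completely in $K$. Then the ray class field $K(m)$ has degree at least $2^{k-[K:\mathbb Q]}$ over $K(m)\cap K(X_{\rm fin})$.*

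So for these fields (Q1), and the stronger questions (Q2) and (Q3) of [BS3], have negative answers whenever Frobenius lifts are given at all or almost all primes. Reducedness is no restriction here, since one can pass to $\mathcal X_{\rm red}$.

Theorem A follows from a structure theorem. A **standard variety** is a torsor $Y$ over $\bar K$ under a torus $\mathbb T$, over an abelian variety $A$ with complex multiplication, with the following action of $M$. Each $a\in M$ acts by a map $[a]$ that covers an isogeny of $A$, fixes a base point above $0$, and satisfies $[a](ty)=t^{\mathrm{Nm}\,a}[a](y)$ for $t\in\mathbb T$.

**Theorem B.** *Let $\mathcal X$ be a Λ-scheme and let $N$ be sufficiently divisible.*

1. *If $X$ is normal, each component of $X_{\bar K}$ has a dense open subset that is $M$-equivariantly isomorphic to $Y/G$. Here $Y$ is standard and $G$ is a finite group of automorphisms commuting with $M$.*
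2. *In general, there is a surjective, quasi-finite, $M$-equivariant morphism $Y_1\sqcup\dots\sqcup Y_r\to X_{\bar K}$ with each $Y_i$ standard.*

**Theorem C (toric uniformization).** *Suppose $K$ contains no CM field, for example $K=\mathbb Q$. After enlarging $N$, every Λ-scheme admits a finite surjective morphism*
$$\coprod_{i=1}^r W_i\times\operatorname{Spec}O_{H_i}[1/N]\longrightarrow\mathcal X$$
*commuting with all $\psi_{\mathfrak p}$, $\mathfrak p\nmid N$. Here $W_i$ is a toric variety, $H_i/K$ is finite abelian, and $\psi_{\mathfrak p}$ acts by the $\mathrm{Nm}(\mathfrak p)$-th power map and the Artin symbol. If $X$ is normal, each component of $X_{\bar K}$ is the quotient of a toric variety by a finite group.*

In particular, let $R$ be a reduced torsion-free λ-ring that is finitely generated as a ring. Then some $R[1/N]$ embeds in a finite product of monoid rings $\mathbb Z[1/N,\zeta_N][P_i]$. The product is finite over $R[1/N]$, and the embedding respects the Adams operations prime to $N$.

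We say nothing about the fibres at the inverted primes, or about the sparser sets of primes also allowed in [BS3].

### Method

At a dense set of fixed points, the multipliers of the $\psi_a$ are algebraic Hecke characters (§3). This forces the linearizing coordinates to have the arithmetic size of $G$-functions, and hence to satisfy linear differential equations (§4). The monodromy is affine and virtually unipotent (§5). Hodge theory and Frobenius weights then identify the quotient (§6).

The use of Poincaré maps for commuting endomorphisms goes back to Julia and Fatou; see [DS, JSX]. The auxiliary function argument of §4, which replaces equidistribution, follows the method of the Chudnovskys and André; see [An, CDT].

## 2. Preliminaries

A **monomial** is a character $\mu(a)=\prod_\sigma\sigma(a)^{n_\sigma}$ of $K^*$, where $\sigma$ runs over the embeddings $K\to\bar K$ and $n_\sigma\in\mathbb Z$. It is **effective** if all $n_\sigma\ge0$. Write $n_{\rm id}(\mu)$ for the exponent of the given embedding.

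Let $\Xi$ be the group of monomials that are trivial on a subgroup of finite index in $O_K^*$. We use these standard facts [Se, II.3].

- $\Xi$ is stable under $\mathrm{Gal}(\bar K/\mathbb Q)$.
- Each $\mu\in\Xi$ has a **weight** $w=n_\sigma+n_{\bar\sigma}$, independent of $\sigma$. For $a\in M$, all conjugates of $\mu(a)$ have absolute value $(\mathrm{Nm}\,a)^{w/2}$.
- If $K$ contains no CM field, $\Xi$ is generated by $\mathrm{Nm}$.

Throughout, $L$ is a sufficiently large finite Galois extension of $\mathbb Q$ containing the ray class field of $K$ modulo $N\infty$. For a prime $\mathfrak P\nmid N$ of $L$, choose a generator $a_{\mathfrak P}\in M$ of $\mathrm{Nm}_{L/K}\mathfrak P$. Then $\psi_{a_{\mathfrak P}}$ lifts the Frobenius of $\mathcal X\otimes O_L/\mathfrak P$.

Call $\mathfrak P$ **split** if the rational prime below it splits completely in $L$. In that case:

$$\text{the valuations of $\mu(a_{\mathfrak P})$ at the conjugates of $\mathfrak P$ are the exponents $n_\sigma$, and }v_{\mathfrak P}(\mu(a_{\mathfrak P}))=n_{\rm id}(\mu).\tag{1}$$

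**Lemma 1.** *If $c\ne0$ and all $c\mu(a)$, $a\in M$, lie in a finitely generated subring of $\mathbb C$, then $\mu$ is effective.*

*Proof.* Adjoin $c^{-1}$ and $O_L$ to the ring. By the Nullstellensatz it has an $O_L$-algebra homomorphism to some $O_{L'}[1/N']$. Apply (1) with $\mathfrak P$ large. ∎

The next lemma needs only one Frobenius lift. Fix an embedding $\bar K\to\mathbb C_p$ above $\mathfrak p$, and call the points of $\mathcal X(O_{\mathbb C_p})$ integral.

**Lemma 2.** *The map $\psi_{\mathfrak p}$ is quasi-finite on a neighbourhood of the fibre $\mathcal X_{\mathfrak p}$. Each residue class of integral points contains at most one $\psi_{\mathfrak p}$-periodic point, and exactly one if $\mathcal X$ is smooth there. Such a point $y$ is algebraic and unramified, and $\psi_{\mathfrak p}y=\mathrm{Frob}(y)$.*

*Proof.* The quasi-finite locus is open and contains $\mathcal X_{\mathfrak p}$.

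Locally $\psi_{\mathfrak p}^*g=g^q+\varpi g'$, with $q=\mathrm{Nm}\,\mathfrak p$ and $\varpi$ a uniformizer. So points at distance $r<1$ are sent to points at distance at most $\max(r^q,|\varpi|r)$. This gives uniqueness. It also gives existence, by iterating on an unramified lift.

By uniqueness, $y$ is isolated among the fixed points of an iterate, so it is algebraic. Finally, apply uniqueness to $y$ and its inertia conjugates, and to $\psi_{\mathfrak p}y$ and $\mathrm{Frob}(y)$. ∎

**Lemma 3** (cf. [BS2])**.** *Let $\Sigma\subset X(\bar K)$ be finite and stable under almost all $\psi_{\mathfrak p}$. Then $\Sigma$ is Galois stable, the Galois action is abelian, and $\psi_{\mathfrak p}=\mathrm{Frob}_{\mathfrak p}$ on $\Sigma$ for almost all $\mathfrak p$.*

*Proof.* At almost all places, the conjugates of the points of $\Sigma$ are integral with distinct reductions. Frobenius therefore acts on them as $\psi_{\mathfrak p}$. Apply Chebotarev's theorem. ∎

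A fibre of a normal flat scheme has no embedded points. This gives the following criterion.

**(F)** On a normal flat separated scheme of finite type, an endomorphism that equals Frobenius on a dense reduced open subscheme of a fibre equals Frobenius on the whole fibre.

Since $\psi_{\mathfrak p}$ fixes the underlying space of $\mathcal X_{\mathfrak p}$ and is quasi-finite near it, almost every $\psi_{\mathfrak p}$ maps each irreducible component of $\mathcal X$ dominantly to itself. It then lifts to the normalization, and by (F) almost all these lifts are Frobenius lifts.

**In §§3–6 we therefore assume that $\mathcal X$ is normal and integral and that all $\psi_{\mathfrak p}$ are dominant.** We also assume $d=\dim X\ge1$, since Lemma 3 handles dimension zero.

## 3. The multipliers are Hecke characters

Call a smooth point $x\in X(\bar K)$ **good** if, for $N$ sufficiently divisible, $M$ fixes $x$ and acts on $T_xX$ in some basis by
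$$\chi(a)=\operatorname{diag}(\chi_1(a),\dots,\chi_d(a)),$$
where each $\chi_i\in\Xi$ is effective and $n_{\rm id}(\chi_i)=1$. The $\chi_i$ then have positive weight. So for a non-unit $a$, the matrix $\chi(a)$ is expanding at every archimedean place.

**Proposition 4.** *Good points are Zariski dense in $X_{\bar K}$.*

*Proof.* Goodness is invariant under $\mathrm{Gal}(\bar K/K)$. So it suffices to find a good point in any dense open $X'\subset X$.

*Step 1: a formal torus.* Choose a large prime $\mathfrak l$ with $K_{\mathfrak l}=\mathbb Q_\ell$ and an embedding $\bar K\to\mathbb C_\ell$ above it. Put $f=\psi_{\mathfrak l}$.

On the smooth part of $\mathcal X_{\mathfrak l}$, the linearization of the operator $f^*/\ell$ on one-forms is generically invertible. Indeed, its determinant sends $\bigwedge dt_i$ to $\bigwedge(t_i^{\ell-1}dt_i+dg_i)$, whose image under the Cartier operator is $\bigwedge dt_i$. Choose an $\bar{\mathbb F}_\ell$-point where it is invertible, outside the closure of $X\setminus X'$. Let $x$ be its periodic lift.

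Let $R$ be the ring of Witt vectors of $\bar{\mathbb F}_\ell$, with Frobenius $\tau$. Write the completion of $\mathcal X_R$ along $x$ as $R[[t_1,\dots,t_d]]$. The Frobenius lift $\varphi=f^*\otimes\tau$ preserves the ideal $(t)$, and $\varphi/\ell$ is bijective on $(t)/(t)^2$. By Lang's theorem we may assume $\varphi(t_i)\equiv\ell t_i \bmod (t)^2$.

The equation $\varphi(u)=u^\ell$ has a unique solution $u\in1+(t)$ with any prescribed linear term in $\sum\mathbb Z_\ell t_i$, and no other solutions in $1+(t)$. To see this, divide the equation by $\ell$. In each degree $k\ge2$ one must then invert $1-\ell^{k-1}\tau$, which is bijective.

The solutions $u_i=1+t_i+\cdots$ identify the completion with a formal torus $\hat T$. (These are the usual canonical coordinates; cf. [Mo, III.1].) Any $\psi_{\mathfrak a}$ fixing $x$ commutes with $\varphi$, so it sends each $u_i$ to a product of $\mathbb Z_\ell$-powers of the $u_j$. It is thus an endomorphism of $\hat T$, and it acts by the same matrix on the tangent space and on the Tate module.

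*Step 2: a reciprocity law.* The integral $f$-periodic points whose reductions lie in a given finite field form a finite set stable under all $\psi_{\mathfrak p}$. By Lemmas 2 and 3, the Galois orbit $\Sigma_0$ of $x$ consists of such points, and it is permuted by $f$ and by almost all $\psi_{\mathfrak p}$. Put
$$\Sigma_n=\{y\in\mathcal X(O_{\mathbb C_\ell}):f^ny\in\Sigma_0\}.$$
The map $f^n$ is quasi-finite at these points, so $\Sigma_n$ is a finite set of algebraic points. By Lemma 3 it is Galois stable, with abelian action. Its fibre over $f^nx$ is $\hat T[\ell^n]$.

We claim there is a finite set $S$, *independent of $n$*, such that each $\mathfrak p\notin S$ is unramified in $K(\Sigma_n)$ and satisfies $\psi_{\mathfrak p}=\mathrm{Frob}_{\mathfrak p}$ on $\Sigma_n$. Choose $S\ni\mathfrak l$ so that for $\mathfrak p\notin S$:

- $\Sigma_0$ is integral above $\mathfrak p$, and $\psi_{\mathfrak p}=\mathrm{Frob}_{\mathfrak p}$ on $\Sigma_1\supset\Sigma_0$;
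- $\mathcal X_{\mathfrak p}$ is smooth at its set $\eta$ of generic points, $f^{-1}\eta=\eta$, and $f$ is finite over a neighbourhood of $\eta$.

The second condition passes from $f$ to $f^n$.

Let $\mathfrak p\notin S$. A power of $\psi_{\mathfrak p}$ fixes $\Sigma_0$ pointwise and is bijective on $\hat T[\ell]$. It is therefore an automorphism of $\hat T$. Since Galois is transitive on $\Sigma_0$, it follows that $\psi_{\mathfrak p}$ permutes each $\Sigma_n$.

We do not know that $\Sigma_n$ is $\mathfrak p$-integral, so we change the model. Factor $f^n$ as
$$\mathcal X\xrightarrow{\ j\ }\mathcal X_n\xrightarrow{\ \nu\ }\mathcal X,$$
where $\nu$ is the normalization of $\mathcal X$ in the field extension $(f^n)^*$. The map $\psi_{\mathfrak p}$ lifts to $\mathcal X_n$. By the second condition, $j$ is an isomorphism over the generic points of $(\mathcal X_n)_{\mathfrak p}$. So the lift is a Frobenius lift, by (F).

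The points of $j(\Sigma_n)$ are $\psi_{\mathfrak p}$-periodic, and they are $\mathfrak p$-integral because $\nu$ is finite. By Zariski's main theorem, $j$ is an open immersion on its quasi-finite locus, so it is injective on $\Sigma_n$. Lemma 2 for $\mathcal X_n$ now proves the claim.

*Step 3: the eigenvalues.* Let $\mathcal G$ be the Galois group of $K(\bigcup\Sigma_n)/K$, and $\mathcal G_x$ the stabilizer of $x$. By Steps 1 and 2, $\mathcal G_x$ acts linearly on the Tate module of $\hat T$. Call this representation $\rho$. For $\mathfrak a$ prime to $S$ and fixing $x$, we have $\rho(\mathrm{Art}\,\mathfrak a)=d_x\psi_{\mathfrak a}$.

These commuting operators are defined over $K(x)$, so their eigenvalues lie in one number field. Extend each eigencharacter of $\rho$ to $\mathcal G$. As $\mathcal G_x$ has finite index, the Frobenius values still lie in one number field.

By the theorem of Serre, Waldschmidt and Henniart [He], an $\ell$-adic Galois character with this property comes from an algebraic Hecke character. So, after enlarging $N$, the eigenvalues of $d_x\psi_a$ are monomials $\chi_i\in\Xi$.

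Inertia at $\mathfrak l$ acts on the Tate module by the cyclotomic character, whose monomial is $\mathrm{Nm}$. Hence $n_{\rm id}(\chi_i)=1$. All $d_x\psi_a$ preserve a lattice over some $O_L[1/N']$, so the $\chi_i$ are effective by (1).

*Step 4: semisimplicity.* Let $\lambda(a)$ be a matrix entry, in an algebraic basis, of the logarithm of the unipotent part of $d_x\psi_a$. Then $\lambda$ is a homomorphism from $M$ to the additive group of a number field. By continuity of $\rho$ and class field theory,
$$\lambda(a)=\sum_\sigma c_\sigma\log_\ell\sigma(a)\qquad(c_\sigma\in\mathbb C_\ell).$$

Take elements $a_{\mathfrak P}$ for split $\mathfrak P$ above distinct rational primes. By (1), all their images under all $\sigma$ are multiplicatively independent. In the group they generate, $\ker\lambda$ has infinite rank. Choose independent $b_1,\dots,b_k$ in this kernel, with $k>r^2$, where $r=[K:\mathbb Q]$.

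By Waldschmidt's theorem [Wa] (see also [Da]), an $r\times k$ matrix of $\ell$-adic logarithms of multiplicatively independent algebraic $\ell$-adic units has rank at least $rk/(r+k)$. So $(\log_\ell\sigma(b_j))$ has rank $r$, and all $c_\sigma$ vanish. Thus $x$ is good. ∎

## 4. The linearizing coordinates are holonomic

Fix a component $Z$ of $X_{\bar K}$ and a good point $x\in Z$. Choose algebraic local coordinates $t=(t_1,\dots,t_d)$ at $x$, defined over $L$, in which $d_x\psi_a=\chi(a)$. For almost all $\mathfrak P$, all the series $\psi_a(t)$, $a\in M$, are $\mathfrak P$-integral, and
$$\psi_{a_{\mathfrak P}}(t)\equiv(t_1^q,\dots,t_d^q)\bmod\mathfrak P,\qquad q=\mathrm{Nm}\,\mathfrak P.\tag{2}$$

For a multi-index $m$ we have $n_{\rm id}(\chi^m)=|m|$. By (1), $\chi(a_{\mathfrak P})$ therefore has no resonances when $\mathfrak P$ is split. The formal coordinate $z=t+O(t^2)$ that linearizes one such map linearizes every map commuting with it. Thus $z\circ\psi_a=\chi(a)z$ for all $a\in M$.

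Write $z_j=\sum c_{j,m}t^m$. Comparing coefficients gives
$$(\chi_j(a)-\chi^m(a))\,c_{j,m}=\sum_{|m'|<|m|}c_{j,m'}\,[t^m]\,\psi_a(t)^{m'}.\tag{3}$$

For a finite family $y$ of series over $L$, put
$$h_n(y)=\sum_v d_v\log\max(1,|c|_v),\qquad d_v=[L_v:\mathbb Q_v]/[L:\mathbb Q],$$
where the maximum is over all coefficients $c$ of degree at most $n$.

**Proposition 5.** *The series $z$ converges near $0$ at every place, and $h_n(z)=O(n)$.*

*Proof.* (a) *Convergence.* At archimedean places this is Poincaré's linearization theorem.

At $v\mid p$, choose finitely many $a_k\in M$, $p$-adically close to $1$, whose logarithms form a basis of $K\otimes\mathbb Q_p$. The matrix $(\log\sigma(a_k))$ is invertible, and $n_{\rm id}(\chi^m/\chi_j)=|m|-1$. Hence there is $c>0$ with
$$\max_k|\chi^m(a_k)-\chi_j(a_k)|_v\ge c\,\big||m|-1\big|_v\quad\text{for all }m.$$
Rescale $t$ so that the $\psi_{a_k}$ are $v$-integral. Then (3) gives $|c_{j,m}|_v\le C^{|m|}/|(|m|-1)!|_v$, which grows at most exponentially.

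Each place thus contributes $O(n)$ to $h_n(z)$, and we may ignore finitely many places. From now on $\mathfrak P\mid p$ is large, with $|p|=1/p$.

(b) *Low degrees.* Let $C_0$ bound the total degrees of the $\chi_i$, and suppose $|m|\ge2$ and $C_0|m|<p$. The embeddings $\sigma$ reduce modulo $\mathfrak P$ to independent linear forms on the $\mathbb F_p$-vector space $O_K/p$. So $\chi_j-\chi^m$ is a nonzero polynomial on this space, of degree less than $p$. It is nonzero at some point, and $M$ surjects onto $O_K/p$. By (3) and induction, $c_{j,m}$ is $\mathfrak P$-integral.

Hence only primes $p\le C_0n$ contribute to $h_n(z)$.

(c) *High degrees.* Put $g=\psi_{a_{\mathfrak P}}$ and $\alpha=\chi(a_{\mathfrak P})$. There is an integer $C_1$, independent of $\mathfrak P$, with $1\le v_{\mathfrak P}(\alpha_i)\le C_1$. For $|m|>C_1$ we get $v_{\mathfrak P}(\alpha_j-\alpha^m)\le C_1$. Together with (b) and (3), this gives $|c_{j,m}|\le p^{C_1|m|}$. So $z$ has Gauss norm at most $1$ at radius $p^{-C_1}$.

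By (2), $g$ maps the polydisc of radius $p^{-s}$ into that of radius $p^{-\min(ps,\,s+1)}$. With $k=\lceil\log n/\log p\rceil+C_1$, the iterate $g^k$ therefore maps radius $p^{-1/n}$ into radius $p^{-C_1}$. From $z=\alpha^{-k}z\circ g^k$ we obtain
$$|c_{j,m}|\le p^{C_1k+1}\qquad(|m|\le n).$$
So each $p\le C_0n$ contributes $O(\log n)$, uniformly. There are $O(n/\log n)$ such primes. ∎

Fix a non-unit $b\in M$. The local inverse of $z$ extends to the **Poincaré map**
$$\Phi:\mathbb C^d\to Z(\mathbb C),\qquad\Phi(w)=\psi_b^k\big(z^{-1}(\chi(b)^{-k}w)\big)\quad(k\gg0).$$
It is holomorphic, and $\Phi\circ\chi(a)=\psi_a\circ\Phi$ for all $a\in M$. The $t_i$, and all derivatives of the $z_j$ with respect to $t$, pull back under $\Phi$ to meromorphic functions on $\mathbb C^d$.

**Proposition 6.** *The $z_j$ and all their derivatives span a finite-dimensional vector space over $L(t)$.*

*Proof.* By Proposition 5 there is a single constant $C$ such that $h_n(y)\le Cn+o(n)$ for every finite family $y$ of derivatives. Suppose that $y_1,\dots,y_s$ are linearly independent derivatives, with $s=2k^d$. We will bound $k$.

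For $D$ large, we seek polynomials $P_i\in L[t]$ of degree at most $D$, not all zero, such that $F=\sum P_iy_i$ vanishes to order $kD$ at $0$. There are at least twice as many unknowns as equations. Siegel's lemma [BG, §2.9] gives a solution $P$ of projective height $h(P)\le CkD+o(D)$.

We have $F\ne0$. Let $n\ge kD$ be its order, and let $\beta\ne0$ be a coefficient of degree $n$.

A meromorphic function on $\mathbb C^d$ is a quotient of locally coprime entire functions. So there are entire $H_1,H_2$, equal to $1$ at $0$, that clear the denominators of the $t_i\circ\Phi$ and of the $y_i\circ\Phi$ respectively. The function $H_1$ does not depend on $k$.

The function $H_1^DH_2\cdot(F\circ\Phi)$ is entire and has the same lowest homogeneous part as $F$. Let $v_0$ be the given archimedean place. Cauchy's estimate at radius $R$ gives
$$\log|\beta|_{v_0}\le\log|P|_{v_0}-n\log R+c(R)D+o(D),$$
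where $c(R)\ge0$ is independent of $k$. Estimate $\beta$ trivially at the other places. The product formula gives
$$0\le\big(2C-d_{v_0}\log R+c(R)/k\big)\,n+o(n).$$
Choose $R$ with $d_{v_0}\log R\ge2C+1$ and let $D\to\infty$. Then $k\le c(R)$. ∎

## 5. The monodromy group

A basis of the space in Proposition 6 satisfies an integrable linear differential system with coefficients in $L(t)$. So there is a smooth dense open $U\subset Z$, defined over $\bar K$, such that $z$ continues analytically along every path in $U(\mathbb C)$. Every branch of $z$ is a local section of $\Phi$. Put
$$\Omega=\{w\in\mathbb C^d:\Phi(w)\in U,\ d_w\Phi\text{ invertible}\}.$$
This is the complement of a proper analytic subset, so it is connected. Hence every local section of $\Phi$ over $U$ is a branch of $z$, and $\Phi:\Omega\to U(\mathbb C)$ is a covering.

**Lemma 7.** *Let $x'\in U$ be good, with linearizing coordinate $z'$. Every branch of $z$ at $x'$ is an invertible affine function of $z'$.*

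*Proof.* The group $\pi_1(U)$ is finitely generated, so the monodromy matrices of the system have entries in a finitely generated ring. For fixed $j$ and $m$, the coefficients of $z'^m$ in all branches of $z_j$ therefore lie in a finitely generated ring.

Enlarge $N$ so that $M$ acts at $x'$ by monomials $\chi'$. If $s$ is a branch at $x'$, then $\chi(a)\circ s\circ\psi_a^{-1}$ is a section of $\Phi$, hence again a branch. This operation multiplies the coefficient by $(\chi_j/\chi'^m)(a)$. If the coefficient is nonzero, Lemma 1 gives
$$0\le n_{\rm id}(\chi_j/\chi'^m)=1-|m|.$$
So $s$ is affine. It is invertible because it is a section of $\Phi$. ∎

Thus the Poincaré map at any good point of $U$ differs from $\Phi$ by an affine change of variable. **We may therefore assume $x\in U$**, so that $0\in\Omega$.

Let $\Gamma$ be the group of affine automorphisms $\gamma$ of $\mathbb C^d$ with $\Phi\gamma=\Phi$. It acts freely on $\Omega$. By Lemma 7 it is transitive on the fibre of $\Omega$ over $x$. So $U(\mathbb C)=\Omega/\Gamma$, and $\Gamma$ is finitely generated. The maps $\theta_a(\gamma)=\chi(a)\gamma\chi(a)^{-1}$ send $\Gamma$ into itself.

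The orbit $\Gamma\cdot0$ consists of isolated points of the analytic set $\Phi^{-1}(x)$. Hence:

$$\text{only finitely many $\gamma\in\Gamma$ send $0$ into a given compact set.}\tag{4}$$

We use Malcev's theory [Ra, Ch. II]. In particular, a discrete subgroup of a real unipotent group is a cocompact lattice in its real Zariski closure.

**Proposition 8.** *The unipotent elements of $\Gamma$ form a normal subgroup $\Gamma_0$ of finite index, and each $\theta_a$ acts trivially on $G=\Gamma/\Gamma_0$. Let $\mathcal N$ be the real Zariski closure of $\Gamma_0$, with Lie algebra $\mathfrak n$. Then $M$ acts diagonalizably on $\mathfrak n\otimes_{\mathbb R}\mathbb C$, by effective elements of $\Xi$ of positive weight.*

*Proof.* The map $\theta_a$ multiplies the $i$-th translation coordinate by $\chi_i(a)$, and the $(i,j)$ entry of the linear part by $(\chi_i/\chi_j)(a)$. By Lemma 1, that entry vanishes on $\Gamma$ unless $\chi_i/\chi_j$ is effective. An effective element of $\Xi$ is trivial or has positive weight. So the linear parts are block triangular, and
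$$\Delta(\gamma)=\lim_{k\to\infty}\theta_b^{-k}(\gamma)$$
is the block diagonal part of the linear part of $\gamma$.

The map $\Delta$ is a homomorphism with $\Delta\theta_a=\Delta$. Define $\Gamma_0=\ker\Delta$. It is unipotent, and it is discrete by (4). The characters of $\mathfrak n\otimes\mathbb C$ are among the $\chi_i$, the nontrivial effective $\chi_i/\chi_j$, and their complex conjugates.

For $\gamma\in\Gamma$ we have $\theta_b(\gamma)\gamma^{-1}\in\Gamma_0$. Since $\theta_b\mathcal N=\mathcal N$, it follows that $\gamma\,\theta_b^{-k}(\gamma)^{-1}\in\mathcal N$ for all $k$. In the limit, $\gamma\in\mathcal N\Delta(\gamma)$, so $\gamma(0)\in\mathcal N\cdot0$.

By cocompactness, every coset $\Gamma_0\gamma$ has a representative sending $0$ into a fixed compact set. So $G$ is finite by (4). Finally, $\gamma$ has the same eigenvalues as the finite-order map $\Delta(\gamma)$, so $\Gamma_0$ contains every unipotent element. ∎

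## 6. Algebraization

The finite cover $U_0=\Omega/\Gamma_0$ of $U$ is a variety over $\bar K$. Let $x_0\in U_0$ be the image of $0$. Each $\chi(a)$ induces a rational self-map $\tilde\psi_a$ of $U_0$ that lifts $\psi_a$. Its Taylor series at $x_0$ is $\psi_a(t)$. So all the $\tilde\psi_a$ are defined over one number field $L$, and they satisfy (2).

Consider an $M$-stable linear subspace $E\subset\mathbb C^d$ and a $\theta$-stable subgroup $\Gamma_E\subset\Gamma_0$ preserving it. Call the pair **algebraic** if $U_E=(E\cap\Omega)/\Gamma_E$ embeds in $U_0$ as a smooth closed subvariety over $\bar K$. The pair $(\mathbb C^d,\Gamma_0)$ is algebraic.

For an algebraic pair and almost all $\mathfrak P$, (2) shows that $\tilde\psi_{a_{\mathfrak P}}$ lifts Frobenius on the completion of a smooth model of $U_E$ along $x_0$.

**Lemma 9.** *Let $(E,\Gamma_E)$ be algebraic.*

1. *If $\Gamma_E=1$, then $E=0$.*
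2. *There is an $M$-equivariant morphism $\alpha:U_E\to B_E$ to a semiabelian variety over $\bar K$ with $\pi_1(B_E)=\Gamma_E^{\rm ab}/\text{torsion}$. It is induced by a linear surjection $h:E\to\operatorname{Lie}B_E$.*
3. *$M$ acts on $H_1$ of the toric part of $B_E$ by $\mathrm{Nm}$, and on $H_1$ of the abelian quotient by effective monomials of weight one.*
4. *The pair $(\ker h,\ \ker(\Gamma_E\to\pi_1B_E))$ is algebraic.*

*Proof.* (1) If $\Gamma_E=1$, every $\tilde\psi_a$ is generically injective on $U_E$, so it induces an automorphism of $L(U_E)$. But $\tilde\psi_{a_{\mathfrak P}}$ preserves the $\mathfrak P$-adic Gauss valuation and induces the $q$-th power map on its residue field. That residue field is a function field of dimension $\dim E$. The $q$-th power map is surjective on it only if $E=0$.

(2) and (3). We first show that $H=\operatorname{Hom}(\Gamma_E,\mathbb Q)$ is a mixed Hodge substructure of $H^1(U_E,\mathbb Q)$.

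Restriction of $H^1$ to a dense open subset is injective. The $\tilde\psi_a^*$ act on the direct limit over such subsets. They respect Hodge structures and preserve $H$. So they preserve the smallest Hodge substructure $H'$ containing $H$.

By [De], $F^1H'_{\mathbb C}$ is a finite-dimensional space of closed logarithmic one-forms, stable under the $\tilde\psi_a^*$. Pull these forms back to $E$. The eigenvalues of $\chi(b)^*$ on monomial forms tend to infinity with the degree, so the pullbacks are polynomial. They are therefore differentials of polynomials, and their periods factor through $\Gamma_E$. Thus $F^1H'_{\mathbb C}\subset H_{\mathbb C}$. The only Hodge types present are $(1,0)$, $(0,1)$ and $(1,1)$, so $H'_{\mathbb C}=F^1+\overline{F^1}$. Hence $H'=H$.

Let $B_E$ be the quotient of the semiabelian Albanese variety of $U_E$ that corresponds to $\operatorname{Hom}(\Gamma_E,\mathbb Z)$, and normalize $\alpha$ by $\alpha(x_0)=0$. Each $\theta_a$ defines an isogeny $g_a$ of $B_E$ with $\alpha\tilde\psi_a=g_a\alpha$. We have just seen that $\alpha$ lifts to an equivariant polynomial map $h:E\to\operatorname{Lie}B_E$. The set $h(\Gamma_E\cdot0)$ is the period lattice, which is Zariski dense. So $h$ and $\alpha$ are dominant.

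Enlarge $L$ so that $B_E$, $\alpha$ and $\operatorname{End}B_E$ are defined over it and the toric part is split. For almost all $\mathfrak P$, these data have good reduction and $\alpha$ remains dominant. The identity $\alpha\tilde\psi_{a_{\mathfrak P}}=g_{a_{\mathfrak P}}\alpha$ then shows that $g_{a_{\mathfrak P}}$ reduces to Frobenius. Its eigenvalues are $q$ on the toric part and, by Weil, have absolute value $q^{1/2}$ on the abelian quotient.

Now $H_1(B_E,\mathbb R)$ is a subquotient of $\mathfrak n$. So Proposition 8 and formula (1) give assertion (3). In particular, every character $\mu$ of $\operatorname{Lie}B_E$ has $n_{\rm id}(\mu)\le1$. A monomial $w^m$ in the $\mu$-component of $h$ satisfies $\chi^m=\mu$, so $|m|\le1$. Thus $h$ is linear, and therefore surjective.

(4) The map $\alpha$ is smooth, and the pair describes its fibre over $0$. ∎

**Proposition 10.** *The quotient $\mathbb C^d/\Gamma_0$ is the analytification of a standard variety $Y$. The map $\Phi$ induces an equivariant morphism $\pi:Y\to Z$, and $Y/G\to Z$ is birational. If $K$ contains no CM field, $Y$ is a torus.*

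*Proof.* *Step 1: the analytic torsor.* Apply Lemma 9 to $(\mathbb C^d,\Gamma_0)$. We get $\alpha:U_0\to B$ and an algebraic pair $(E,\Gamma_1)$, where $\Gamma_1$ is a lattice in $[\mathcal N,\mathcal N]$.

All weights of $\mathfrak n_1=[\mathfrak n,\mathfrak n]$ are at least $2$. Lemma 9(3) for $(E,\Gamma_1)$ then shows that $T=B_E$ is a torus and that $\mathfrak n_1/[\mathfrak n_1,\mathfrak n_1]$ is pure of weight $2$. The weights of $[\mathfrak n,\mathfrak n_1]$ are at least $3$, so
$$[\mathfrak n,\mathfrak n_1]\subset[\mathfrak n_1,\mathfrak n_1]\subset[\mathfrak n,[\mathfrak n,\mathfrak n_1]].$$
By nilpotence, $[\mathfrak n,\mathfrak n_1]=0$. Thus $\Gamma_1$ is central in $\Gamma_0$ and equals $\pi_1(T)$. By parts (4) and (1) of Lemma 9, $E\to\operatorname{Lie}T$ is an isomorphism.

The monoid $M$ acts on $\mathfrak n_1$ by $\mathrm{Nm}$. This is not one of the $\chi_i/\chi_j$, since these have $n_{\rm id}=0$. So $\Gamma_1$ consists of translations, and these span $E$. Consequently $Y^{\rm an}=\mathbb C^d/\Gamma_0$ is a holomorphic torsor under $T(\mathbb C)=E/\Gamma_1$ over $B(\mathbb C)$, and it contains $U_0(\mathbb C)$ as an open subset.

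The nonempty fibres of $\alpha$ are connected. The fibre through $x_0$ is an open subvariety of $T$, so it is rational. The cover $U_0$ and the fibres of $\alpha$ do not depend on the good base point in $U$. So the fibres over a Zariski dense subset of $B$ are rational.

*Step 2: the torsor is algebraic.* Choose a smooth compactification $\bar U$ of $U_0$, projective over $B$, with simple normal crossings boundary. Over a dense open $V\subset B$, all its strata are smooth. Some fibre over $V$ is rational, so all fibres $\bar U_g$, $g\in V$, are simply connected.

A character $c$ of $T$ defines a monodromy-invariant class in $H^1(\alpha^{-1}(g),\mathbb Z)$. Its residues define a divisor supported on the boundary of $\bar U$. On each $\bar U_g$ this divisor is homologically trivial, hence principal. By the seesaw theorem it is principal on the generic fibre. So there is $u_c\in\bar K(U_0)$ whose restriction to a general fibre is a unit with winding class $c$. The divisor of $u_c$ on $U_0$ is pulled back from $B$, so after multiplying by a function on $B$ we may assume that $u_c$ is a unit at $x_0$.

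Since $\chi(b)$ acts on $E$ by $\mathrm{Nm}\,b$, the function $\tilde\psi_b^*u_c/u_c^{\mathrm{Nm}\,b}$ has zero winding class on a dense open subset of a general fibre. It is therefore constant on that fibre. For $e\in E$, it follows that the derivative $\partial_e\log u_c$ is invariant under $\chi(b)$. This derivative is holomorphic at $0$, so it is constant. Hence
$$u_c(ty)=c(t)\,u_c(y)\qquad(t\in T).$$

On $\Omega$, the function $u_c$ satisfies a monic equation with coefficients in $\Phi^*\mathbb C(Z)$. These coefficients are meromorphic on $\mathbb C^d$, so $u_c$ extends meromorphically to $Y^{\rm an}$. It is thus a meromorphic section of the line bundle on $B(\mathbb C)$ associated with $c$. Its divisor avoids a dense open subset of $B$ defined over $\bar K$, so that divisor is algebraic and defined over $\bar K$.

Let $c$ run through a basis of characters. These divisors define an algebraic $T$-torsor $Y\to B$ with analytification $Y^{\rm an}$. The inclusion $U_0\to Y$ is given by $(\alpha,(u_c))$, so it is birational.

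A rational map from a smooth variety that extends holomorphically is a morphism. So $\Phi$, the maps $\chi(a)$ and the elements of $G$ induce morphisms $\pi$, $[a]$ and automorphisms of $Y$, all over $\bar K$. The map $Y/G\to Z$ is birational because $U_0/G=U$.

*Step 3: $Y$ is standard.* Let $A$ be the abelian quotient of $B$. The variety $B$ is open in a vector bundle over $A$, so $\operatorname{Pic}A\to\operatorname{Pic}B$ is surjective. Thus $Y$ is a torsor over $A$ under the product $\mathbb T$ of $T$ and the toric part of $B$.

A morphism of tori is a translate of a homomorphism. On $\pi_1(\mathbb T)\subset\Gamma_0$, the map $\theta_a$ is semisimple with sole eigenvalue $\mathrm{Nm}\,a$. Hence $[a](ty)=t^{\mathrm{Nm}\,a}[a](y)$.

The characters of $\operatorname{Lie}A$ are among the $\chi_i$ and have weight one. So they have $n_{\rm id}=1$, while their complex conjugates have $n_{\rm id}=0$. The Hodge decomposition of $H_1(A,\mathbb C)$ is therefore a decomposition into sums of $M$-eigenspaces. Every endomorphism of $H_1(A,\mathbb Q)$ commuting with $M$ then lies in $\operatorname{End}(A)\otimes\mathbb Q$. This commutant contains a commutative semisimple algebra of dimension $2\dim A$, so $A$ has complex multiplication.

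If $K$ contains no CM field, $\Xi$ has no element of weight one, and $A=0$. ∎

**Lemma 11.** *The morphism $\pi$ is quasi-finite.*

*Proof.* Spread out $Y\to A$, its base point and $\pi$ over some $O_L[1/N']$. Isogenies of abelian schemes and isomorphisms of rigidified line bundles extend from the generic fibre. So every $[a]$ extends to a finite endomorphism of the model.

Let $F\subsetneq Y$ be the closed set where $\pi$ is not quasi-finite. Suppose $c\in F(\bar K)$, and choose a curve through $c$ that $\pi$ contracts. For almost all $\mathfrak P$, the point $c$ is integral, and so is every $y\in[a_{\mathfrak P}]^{-1}(c)$. By Lemma 2, $\pi(y)$ is isolated in its fibre under $\psi_{a_{\mathfrak P}}$. So $\pi$ contracts the components through $y$ of the inverse image of the curve, and $y\in F$.

Let $w\in\mathbb C^d$ lift $c$. The inverse image of $F$ in $\mathbb C^d$ thus contains $\theta_a^{-1}(\Gamma_0)\,\chi(a)^{-1}w$ for elements $a$ of arbitrarily large norm. As $\mathrm{Nm}\,a\to\infty$, the point $\chi(a)^{-1}w$ tends to $0$, and $\theta_a^{-1}$ shrinks a compact fundamental set for $\Gamma_0$ in $\mathcal N$ to the identity. So this analytic set contains $\mathcal N\cdot0$.

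The tangent space of $\mathcal N\cdot0$ at $0$ spans $\mathbb C^d$ over $\mathbb C$: it contains the periods of $T$, and its image in $\operatorname{Lie}B$ contains the periods of $B$. No proper complex analytic subset contains such a real analytic submanifold. This is a contradiction. ∎

## 7. Proofs of the theorems

### Proof of Theorem B

Part 1 follows from Proposition 10, Lemma 11 and Zariski's main theorem.

For part 2, we use induction on the dimension. By §2 we may assume that $\mathcal X$ is normal and integral. Write $Z^\circ=Y/G$ for the open subset of the component $Z$. The map $\psi_a:Z^\circ\to Z^\circ$ is finite, so the open immersion $Z^\circ\to\psi_a^{-1}Z^\circ$ is proper, hence an equality. Thus $Z\setminus Z^\circ$ is $M$-stable.

Let $D$ be the union of all Galois conjugates of all the sets $Z\setminus Z^\circ$. If $\mathfrak a\mathfrak b=(a)$ with $a\in M$, then $\psi_{\mathfrak a}(D)\subset\psi_{\mathfrak b}^{-1}(D)$. The ray class group is finite, so finitely many $\mathfrak b$ suffice for all $\mathfrak a$.

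Hence the closure of $\bigcup_{\mathfrak a}\psi_{\mathfrak a}(D)$ in $\mathcal X$ is a Λ-scheme of smaller dimension. It contains every point of $X_{\bar K}$ not already covered, and induction applies. ∎

### Proof of Theorem A

Let $K'$ be the Galois closure of $K$ over $\mathbb Q$, and take $N$ as in Theorem B. Put
$$J=\{u\in\hat O_K^*:\ u\equiv1\bmod N,\ \ \mu(u)=1\text{ in }\hat O_{K'}^*\text{ for all }\mu\in\Xi\}.$$

**Claim.** *The image of $J$ under the reciprocity map fixes $X_{\rm fin}$.*

Let $x\in X_{\rm fin}$. Lift it to a point $y$ of one of the varieties $Y=\mathbb C^d/\Gamma_0$ of Theorem B(2). By quasi-finiteness, $y$ has finite $M$-orbit.

We first show that $y$ is the image of $\nu\cdot0$ for some $\nu\in\mathcal N(\mathbb Q)$, where $\mathcal N$ has the rational structure defined by $\Gamma_0$. Since $\theta_b$ is an automorphism of $\mathcal N(\mathbb Q)$, it suffices to treat a $[b]$-periodic point. Replacing $b$ by a power, a lift $w$ then satisfies $\chi(b)w=\gamma w$ for some $\gamma\in\Gamma_0$.

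This equation determines $w$, because the linear part of $\gamma^{-1}\chi(b)$ has eigenvalues $\chi_i(b)\ne1$. On the other hand, $\theta_b-1$ is invertible on $\mathfrak n/\mathfrak n_1$ and on $\mathfrak n_1$, so $\theta_b(\nu)=\gamma\nu$ has a solution in $\mathcal N(\mathbb Q)$. Thus $w=\nu\cdot0$.

Decompose $\log\nu$ into eigenvectors and use the Baker–Campbell–Hausdorff formula. We find an integer $n$ with the following property: if $a\in M$ and $\mu(a)\equiv1\bmod n$ for all characters $\mu$ of $\mathfrak n\otimes\mathbb C$, then $\theta_a(\nu)\nu^{-1}\in\Gamma_0$. Such an $a$ fixes $y$, and hence $x$.

By Lemma 3, there is a multiple $n'$ of $nN$ such that $x$ is defined over the ray class field modulo $n'\infty$, and $\psi_{\mathfrak a}x=\mathrm{Art}(\mathfrak a)x$ for all $\mathfrak a$ prime to $n'$. Given $u\in J$, choose a totally positive $a\equiv u\bmod n'$. Then $a\in M$ and $\psi_ax=x$. On this ray class field, $\mathrm{Art}((a))$ is the image of $u^{\pm1}$. This proves the claim.

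Now suppose $K$ is neither $\mathbb Q$ nor imaginary quadratic. Then $O_K^*$ is infinite, so $\Xi$ has rank less than $[K:\mathbb Q]$. Choose a primitive integer vector $(e_\sigma)$ orthogonal to the exponent vectors of $\Xi$.

Let $p\nmid2N$ split completely in $K$. A prime of $K'$ above $p$ identifies $O_K\otimes\mathbb Z_p$ with $\prod_\sigma\mathbb Z_p$. Let $u_p$ equal $((-1)^{e_\sigma})_\sigma$ at $p$ and $1$ elsewhere. Since $\Xi$ is Galois stable, $u_p\in J$. Since some $e_\sigma$ is odd, $u_p\not\equiv1\bmod p$.

For $m=p_1\cdots p_k$, the $u_{p_i}$ generate a subgroup $(\mathbb Z/2)^k$ of $(O_K/m)^*$. The kernel of $(O_K/m)^*\to\mathrm{Gal}(K(m)/K)$ is the image of $O_K^*$. It has at most $[K:\mathbb Q]$ generators, so it meets this subgroup in at most $2^{[K:\mathbb Q]}$ elements.

The image of $J$ in $\mathrm{Gal}(K(m)/K)$ therefore has order at least $2^{k-[K:\mathbb Q]}$. By the claim, it fixes $K(m)\cap K(X_{\rm fin})$. ∎

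### Proof of Theorem C

By §2 we may assume that $\mathcal X$ is normal and integral, with $d\ge1$. By Proposition 10, $Y=T$ is a torus with origin $x_0$, and $[a]$ is the $\mathrm{Nm}(a)$-th power map.

Let $W$ be the normalization of $Z$ in $\bar K(T)$. Then $T$ is open in $W$, and $Z=W/G$. The maps $[a]$ extend to $W$, and $\pi$ extends to the finite map $W\to Z$.

*Step 1: $W$ is toric.* Let $\mathcal W$ be the normalization in $L(T)$ of the corresponding component of $\mathcal X\otimes O_L[1/N']$. All the $[a]$ extend to $\mathcal W$. For almost all $\mathfrak P$, the torus is dense in $\mathcal W_{\mathfrak P}$, so $[a_{\mathfrak P}]$ is a Frobenius lift by (F).

Factor $[a_{\mathfrak P}]$ as $\mathcal W\xrightarrow{j}\mathcal W'\xrightarrow{\nu}\mathcal W$, with $\nu$ the normalization as in §3. The map $j$ is an open immersion near $\mathcal W_{\mathfrak P}$. The image $j(\mathcal W_{\mathfrak P})$ is dense in $\mathcal W'_{\mathfrak P}$, because the power map is finite on the torus. It is closed, because Frobenius is finite. So $j$ identifies neighbourhoods of the two special fibres.

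The deck group $T[q]$ of $\nu$, where $q=\mathrm{Nm}\,\mathfrak P$, acts on $\mathcal W'_{\bar K}$ and preserves its integral points. Hence translation by any $t\in T[q]$ is a local isomorphism at every $\mathfrak P$-integral point of $W$. Letting $\mathfrak P$ vary, we find for each $y\in W(\bar K)$ a Zariski dense set of $t$ whose translations are local isomorphisms at $y$.

Let $\Theta\subset T\times W\times W$ be the closure of the graph of translation. For general $t$, the fibre $\Theta_t$ is the closure of the graph of $t$. Choose such a $t$ that is a local isomorphism at $y$. Both projections $\Theta\to T\times W$ are birational and quasi-finite at $(t,y,ty)$, hence local isomorphisms there. So for every $y$, the birational map $(t,y)\mapsto(t,ty)$ is biregular at some point of $T\times\{y\}$.

Under exactly this hypothesis, Weil's regularization theorem [Kr, Theorem 3] embeds $W$ equivariantly as an open subset of a variety with a regular $T$-action. The union $W^+$ of the translates of $W$ is normal and contains $T$ as a dense orbit, so it is toric.

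The power map $[b]$ of $W^+$ preserves $W$ and each orbit. Suppose an orbit contained a point outside $W$. Its iterated preimages in that orbit would be dense in the orbit and would lie outside $W$. But the open set $W$ meets every orbit. So $W=W^+$.

*Step 2: descent.* Give $W$ its standard model over $\mathbb Z$, and let $\phi_n$ be its $n$-th power map. Let $\mathfrak P\mid\mathfrak p$ be large, with Frobenius $\tau\in\mathrm{Gal}(L/K)$. By Lemma 2, $\psi_{\mathfrak p}x=\tau x$.

The maps $\pi$ and $\pi^\tau$ are étale along the identity section over $O_{L_{\mathfrak P}}$. So $(\pi^\tau)^{-1}\psi_{\mathfrak p}\pi$ is an integral formal self-map of $T$. It commutes with $[b]$, so it is linear in logarithmic coordinates. It is therefore an endomorphism of the formal torus. Its reduction is Frobenius, and such endomorphisms are determined by their reductions. Hence
$$\psi_{\mathfrak p}\circ\pi=\pi^\tau\circ\phi_{\mathrm{Nm}\,\mathfrak p}.\tag{5}$$

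The same identity holds for every conjugate of $\pi$. The $\psi_{\mathfrak p}$ commute, so by Chebotarev's theorem the Galois action on these conjugates is abelian. Thus $\pi$ is defined over a finite abelian extension $H/K$.

It gives a finite surjective $K$-morphism $W_H\to X$, which spreads out after enlarging $N$. Identity (5) says that this morphism commutes with every $\psi_{\mathfrak p}$, $\mathfrak p\nmid N$. ∎
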